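\documentclass[10pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\title{Permutation instability without Property $(\tau)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmrk}[thm]{Remark}
\newtheorem{qu}[thm]{Question}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ddb}{\partial\bar{\partial}}

\begin{document}

\maketitle

\begin{abstract}
We determine which $S$-arithmetic subgroups of simple groups over number fields are stable in permutations, apart from those acting as lattices on real hyperbolic spaces: they are the virtually free ones. All the others fail even to be weakly locally stable. In particular no irreducible lattice of higher rank is stable, whether or not it has the congruence subgroup property. We also give a spectral obstruction to stability for K\"ahler groups, with a sharp constant. It implies that if a compact K\"ahler manifold has a stable fundamental group and an expanding family of coverings, then its universal cover carries a nonconstant bounded holomorphic function. Our results rest on two isoperimetric theorems, in which a spectral gap for a single space is used to control the sets of small boundary in all of its finite coverings.
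\end{abstract}

\section{Introduction}

A group is \emph{stable in permutations} (or simply \emph{stable}) if its approximate actions on finite sets can be corrected to genuine ones \cite{ArPa,GlRi}. Much of the early interest in this property came from the search for a non-sofic group. Such groups are now known to exist \cite{OAI}, but the problem of deciding which of the classical groups are stable remains. For amenable groups there is a criterion in terms of invariant random subgroups, due to Becker, Lubotzky and Thom \cite{BeLuTh}, and Bradford \cite{Brad} gave a corresponding criterion for his weaker notion of \emph{local stability}. In this paper we consider arithmetic groups, for which no such criterion is available.

The basic result here is due to Becker and Lubotzky \cite{BecLub}: an infinite residually finite group with Property $(T)$, or merely with Property $(\tau)$, is not stable (see \cite{FGS} for a local version). They delete a point from a large transitive action, and use a spectral gap to show that the result is far from every genuine action. The gap is needed for an action which is not known in advance, so one must have $(\tau)$ with respect to \emph{all} subgroups of finite index. For arithmetic groups, automorphic forms supply a gap only for the congruence subgroups. Property $(\tau)$ is false for many lattices in $\SU(n,1)$ \cite{Kazh}. For lattices in products of rank-one groups the usual route to it is through the congruence subgroup problem, which is notoriously difficult in the cocompact case. We show that, outside real hyperbolic geometry, the gap for congruence subgroups is already enough.

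\subsection{Terminology and statement of results}

Let $\Gamma$ be a finitely generated group. For a finite set $Y$ write $d_Y$ for the normalized Hamming metric on $\Sym(Y)$. A sequence of maps $\phi_k:\Gamma\to\Sym(Y_k)$ is an \emph{almost-homomorphism} if $d_{Y_k}(\phi_k(gh),\phi_k(g)\phi_k(h))\to 0$ for all $g,h\in\Gamma$, and is a \emph{partial homomorphism} if each of these sequences of distances is eventually zero. It is \emph{separating} if $d_{Y_k}(\phi_k(g),\id)\to 1$ whenever $g\neq e$.

\begin{defn}
The group $\Gamma$ is \emph{stable} if for every almost-homomorphism $(\phi_k)$ there are homomorphisms $\psi_k:\Gamma\to\Sym(Y_k)$ with $d_{Y_k}(\phi_k(g),\psi_k(g))\to 0$ for all $g\in\Gamma$. We add the word \emph{weakly} if this is asked only of separating $(\phi_k)$, and the word \emph{locally} if $(\psi_k)$ is only asked to be a partial homomorphism.
\end{defn}

Of the four properties so defined, stability is the strongest and weak local stability is the weakest. For finitely presented groups the word ``locally'' makes no difference \cite[Subsection 2.4]{Brad}.

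Let $F$ be a number field, let $\mathbf{G}$ be a simply connected, absolutely almost simple algebraic group over $F$, and let $S$ be a finite set of places of $F$ containing the archimedean ones. We say that $\mathbf{G}(\mathcal{O}_S)$ is \emph{of real hyperbolic type} if $\mathbf{G}(F_v)$ is noncompact for exactly one $v\in S$, and for this $v$ it is a real Lie group locally isomorphic to some $\SO(n,1)$. Two groups are \emph{commensurable} if they have isomorphic subgroups of finite index.

\begin{thm}[Theorem \ref{MainThm}] \label{IntroMainThm}
Let $\Gamma$ be commensurable with an infinite group $\mathbf{G}(\mathcal{O}_S)$ which is not of real hyperbolic type. Then the following conditions are equivalent:
\begin{itemize}
\item[(i)] $\Gamma$ is stable;
\item[(ii)] $\Gamma$ is weakly locally stable;
\item[(iii)] $\Gamma$ is virtually free.
\end{itemize}
\end{thm}

That (iii) implies (i) is a theorem of Lazarovich and Levit \cite{LazLev}. Among the groups which Theorem \ref{IntroMainThm} shows to be unstable are the cocompact irreducible lattices in $\SL_2(\mathbb{R})\times\SL_2(\mathbb{R})$, the quaternionic lattices in products of trees, and the arithmetic lattices in $\SU(n,1)$ for $n\geq 2$. All of these have the Haagerup property.

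Arithmeticity enters only through known bounds on the automorphic spectrum. We deduce Theorem \ref{IntroMainThm} from two general criteria. The first concerns products.

\begin{thm}[Theorem \ref{ProdThm} and Proposition \ref{BLProp}] \label{IntroProdThm}
Let $G_1$ and $G_2$ be compactly generated, second countable, locally compact groups, and let $\Lambda$ be a finitely generated lattice in $G=G_1\times G_2$. Suppose that $\Lambda$ has finite-index subgroups $\Lambda_k$, with indices tending to infinity, such that neither $G_1$ nor $G_2$ has almost invariant vectors in $\bigoplus_k L^2_0(\Lambda_k\backslash G)$. Then no group commensurable with $\Lambda$ is stable.
\end{thm}

The second concerns K\"ahler manifolds. For a K\"ahler manifold $\mathcal{X}$, define the \emph{Harnack constant}:
\begin{equation*}
c(\mathcal{X})=\sup\Big\lbrace \frac{\lvert\nabla w(x)\rvert}{w(x)} : x\in\mathcal{X},\ w:\mathcal{X}\to(0,\infty)\text{ pluriharmonic}\Big\rbrace .
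\end{equation*}

\begin{thm}[Theorem \ref{KahlerRigidThm} and Proposition \ref{BLProp}] \label{IntroKahlerThm}
Let $M$ be a connected compact K\"ahler manifold, or a complex hyperbolic manifold of finite volume, with universal cover $\mathcal{X}$. Suppose that $M$ has connected finite coverings $M_k$, with degrees tending to infinity, such that:
\begin{equation*}
\inf_k\lambda_1(M_k)>c(\mathcal{X})^2/4 .
\end{equation*}
Then no group commensurable with $\pi_1(M)$ is stable.
\end{thm}

The constant $1/4$ cannot be lowered (Remark \ref{SharpRmrk}). If every bounded holomorphic function on $\mathcal{X}$ is constant then $c(\mathcal{X})=0$, so that any expanding family of coverings obstructs stability (Corollary \ref{LiouvilleCoroll}). Behind Theorem \ref{IntroKahlerThm} lies an isoperimetric inequality, which we state here for ball quotients.

\begin{thm}[Corollary \ref{BallCoroll}] \label{IntroIsopThm}
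For each $n\geq 2$ there are $\epsilon,C>0$ with the following property. Let $N$ be a congruence complex hyperbolic manifold of complex dimension $n$, and let $N'$ be any connected finite covering of $N$. If $E\subseteq N'$ has perimeter $\Per(E)\leq\epsilon\vol(N)$, then:
\begin{equation*}
\min\big(\vol(E),\vol(N'\setminus E)\big)\leq C\Per(E).
\end{equation*}
If $N$ is compact, then every closed embedded hypersurface representing a nonzero class in $H_{2n-1}(N;\mathbb{Z}/2)$ has volume at least $\vol(N)/C$.
\end{thm}

Note that $N'$ may have arbitrarily large degree, and arbitrarily small first eigenvalue.

Our proofs draw on several earlier ideas. The almost-homomorphisms we use are those of Becker and Lubotzky. Smoothing an almost invariant set by a Markov operator, and then passing to a level set, is the device used by Kun \cite{Kun} in the presence of Property $(T)$; Bader and Sauer \cite{BadSau} derive isoperimetric and waist inequalities in coverings from that property. The separation of variables in Section \ref{ProdSect} is a quantitative relative of Shalom's superrigidity for reduced cohomology \cite{Shal}. Ioana \cite{Ioana} proved that certain direct products, such as the product of two nonabelian free groups, are unstable; his obstruction is a different one, and concerns reducible lattices. In the K\"ahler case we use an approximate form of the fact that harmonic functions of finite energy are pluriharmonic \cite{Grom,NapRam}. Theorem \ref{IntroIsopThm} may be seen as a finite-volume counterpart of the results of Li and Wang \cite{LiWang}, who restrict the ends of a K\"ahler manifold when the bottom of its spectrum is large. Finally, our results concern stability in the strict sense. They are compatible with \emph{flexible} stability, in which a few points may be added, and which Thom \cite{Thom} has proved for $\SL_d(\mathbb{Z})$ when $d\geq 6$.

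Here is the plan of the paper. In Section \ref{PrelimSect} we isolate the property of a sequence of subgroups which the Becker-Lubotzky argument requires, and collect some analytic facts. We verify this property for lattices in products in Section \ref{ProdSect}, and for K\"ahler manifolds in Section \ref{KahlerSect}. In Section \ref{ArithSect} we recall the spectral bounds we need and prove Theorems \ref{IntroMainThm} and \ref{IntroIsopThm}. The final Section describes the cases which our method does not reach.

\section{Preliminaries} \label{PrelimSect}

\subsection{Notation}

We write $A\sd B$ for the symmetric difference of sets and $\one_A$ for the indicator function of $A$. Norms and inner products without subscripts are those of $L^2$, and $L^2_0$ denotes the functions of mean zero. Measures on covering spaces are not renormalized, so a covering of degree $d$ has $d$ times the volume of its base. The Laplacian $\Delta$ is nonnegative. For a complete connected Riemannian manifold $N$ of finite volume, $\lambda_1(N)$ is the bottom of the spectrum of $\Delta$ on $L^2_0(N)$. Complex hyperbolic space $\mathbb{B}^n$ has holomorphic sectional curvature $-4$.

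\subsection{Rigid sequences of subgroups}

\begin{defn} \label{RigidDefn}
Let $\Lambda$ be a countable group, and let $(\Lambda_k)$ be a sequence of finite-index subgroups with $m_k=[\Lambda:\Lambda_k]\to\infty$. We call $(\Lambda_k)$ \emph{rigid} if the following holds. Suppose that $Z_k$ are finite $\Lambda$-sets admitting equivariant maps $Z_k\to\Lambda/\Lambda_k$, and that $A_k\subseteq Z_k$ satisfy:
\begin{equation} \label{AlmostInvEqn}
\lvert A_k\rvert=O(m_k)\quad\text{and}\quad \lvert gA_k\sd A_k\rvert=o(m_k)\text{ for every }g\in\Lambda .
\end{equation}
Then there are $\Lambda$-invariant subsets $A_k'\subseteq Z_k$ with $\lvert A_k\sd A_k'\rvert=o(m_k)$.
\end{defn}

\begin{ex} \label{TEx}
\normalfont
If $\Lambda$ has Property $(T)$, then every such sequence $(\Lambda_k)$ is rigid. Indeed, let $f_k$ be the orthogonal projection of $\one_{A_k}$ to the invariant vectors in $\ell^2(Z_k)$. Then $\lVert \one_{A_k}-f_k\rVert^2=o(m_k)$, and we may take $A_k'=\lbrace f_k>1/2\rbrace$.
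\end{ex}

\begin{lem} \label{SubgrpLem}
If $(\Lambda_k)$ is rigid in $\Lambda$ and $\Gamma_0\leq\Lambda$ has finite index, then $(\Gamma_0\cap\Lambda_k)$ is rigid in $\Gamma_0$.
\end{lem}

\begin{proof}
Let $t_1=e,\ldots,t_r$ represent the cosets in $\Lambda/\Gamma_0$. The index of $\Gamma_0\cap\Lambda_k$ in $\Gamma_0$ lies between $m_k/r$ and $m_k$. Let $Z_k$ and $A_k$ be as in Definition \ref{RigidDefn}, for the group $\Gamma_0$. The induced $\Lambda$-set $\Lambda\times_{\Gamma_0}Z_k=\bigsqcup_i\lbrace t_i\rbrace\times Z_k$ maps equivariantly to $\Lambda/\Lambda_k$. Its subset $\bigsqcup_i\lbrace t_i\rbrace\times A_k$ satisfies (\ref{AlmostInvEqn}), because if $gt_i=t_jh$ with $h\in\Gamma_0$, then $g$ carries $\lbrace t_i\rbrace\times A_k$ to $\lbrace t_j\rbrace\times hA_k$. Approximate this subset by a $\Lambda$-invariant one, and intersect the latter with $\lbrace t_1\rbrace\times Z_k$.
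\end{proof}

The next Proposition is the argument of \cite{BecLub}, with rigidity in place of Property $(\tau)$.

\begin{propn} \label{BLProp}
Let $\Lambda$ be a finitely generated group with a rigid sequence $(\Lambda_k)$, and let $\Gamma$ be commensurable with $\Lambda$. Then $\Gamma$ is not stable. If the $\Lambda_k$ are normal in $\Lambda$ and decrease to $\lbrace e\rbrace$, then $\Gamma$ is not weakly stable.
\end{propn}

\begin{proof}
Let $\Gamma_0$ be a common finite-index subgroup of $\Gamma$ and $\Lambda$, and for $k\geq 1$ put $\Gamma_k=\Gamma_0\cap\Lambda_k$. This sequence is rigid in $\Gamma_0$ by Lemma \ref{SubgrpLem}. Let $t_1,\ldots,t_r$ represent the cosets in $\Gamma/\Gamma_0$. Write $X_k=\Gamma/\Gamma_k$ and $X_k^0=\Gamma_0/\Gamma_k$, so that $X_k=\bigsqcup_i t_iX_k^0$. Let $x_k\in X_k^0$ be the trivial coset and let $Y_k=X_k\setminus\lbrace x_k\rbrace$. For $g\in\Gamma$ define $\phi_k(g)\in\Sym(Y_k)$ by:
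\begin{equation*}
\phi_k(g)y=\begin{cases} gy & \text{if } gy\neq x_k,\\ gx_k & \text{if } gy=x_k.\end{cases}
\end{equation*}
Each $\phi_k(g)$ disagrees with $g$ at no more than one point, so $(\phi_k)$ is an almost-homomorphism. Under the additional hypothesis it is separating: given $g\neq e$, for large $k$ none of the elements $t_i^{-1}gt_i$ lies in the normal subgroup $\Gamma_k$ of $\Gamma_0$, so $g$ has no fixed point in $X_k$.

Suppose that $(\phi_k)$ is close to a sequence of homomorphisms $\psi_k:\Gamma\to\Sym(Y_k)$. Regard $Y_k$ as a $\Gamma$-set through $\psi_k$, and let $\Gamma_0$ act diagonally on $Z_k=X_k^0\times Y_k$. The sets:
\begin{equation*}
A_k=\lbrace(x,x):x\in X_k^0\setminus\lbrace x_k\rbrace\rbrace
\end{equation*}
satisfy (\ref{AlmostInvEqn}), so there are $\Gamma_0$-invariant $A_k'\subseteq Z_k$ with $\lvert A_k\sd A_k'\rvert=o(\lvert X_k^0\rvert)$. By transitivity, the fibres of the projection $A_k'\to X_k^0$ all have the same size. Since $\lvert A_k'\rvert/\lvert X_k^0\rvert\to 1$, this size is eventually $1$. Thus $A_k'$ is the graph of a $\Gamma_0$-equivariant map $f_k:X_k^0\to Y_k$.

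Extend $f_k$ to a $\Gamma$-equivariant map $X_k\to Y_k$ by $f_k(t_ix)=\psi_k(t_i)f_k(x)$. Then $f_k(x)=x$ for all but $o(\lvert X_k\rvert)$ points $x\in X_k$, so for large $k$ the image of $f_k$ has more than $\lvert X_k\rvert/2$ elements. By transitivity again, the nonempty fibres of $f_k$ all have the same size, so $f_k$ is injective. This is absurd, as $\lvert Y_k\rvert<\lvert X_k\rvert$.
\end{proof}

\subsection{Perimeter and heat flow} \label{HeatSubsect}

Let $\mathcal{X}$ be a complete, simply connected K\"ahler manifold of complex dimension $n$, whose group of holomorphic isometries acts cocompactly. Examples are $\mathbb{B}^n$ and the universal cover of a compact K\"ahler manifold. By an \emph{$\mathcal{X}$-manifold} we mean a finite disjoint union of finite-volume quotients of $\mathcal{X}$ by discrete groups of holomorphic isometries acting freely.

For a measurable subset $E$ of an $\mathcal{X}$-manifold, $\Per(E)$ denotes the total variation of $\one_E$. We use the following standard properties \cite{AFP,MPPP}. Perimeter is lower semicontinuous under $L^1$-convergence. Since the volume is finite, a sequence of sets of bounded perimeter has an $L^1$-convergent subsequence. A set of perimeter zero is, up to a null set, a union of connected components. Finally, for Lipschitz $u$ and continuous $\varphi\geq 0$ we have the coarea formula:
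\begin{equation} \label{CoareaEqn}
\int\varphi(u)\lvert\nabla u\rvert=\int\varphi(t)\Per(\lbrace u>t\rbrace)\,dt .
\end{equation}

We call a function on an $\mathcal{X}$-manifold \emph{regularized} if it has the form $e^{-\Delta}v$, with $v$ measurable and $0\leq v\leq 1$. Such a function is smooth and takes values in $[0,1]$.

\begin{lem} \label{HeatLem}
There is a constant $K$, depending only on $\mathcal{X}$, such that on every $\mathcal{X}$-manifold:
\begin{itemize}
\item[(i)] $\lVert\one_E-e^{-\Delta}\one_E\rVert_{L^1}\leq K\Per(E)$ for every measurable $E$;
\item[(ii)] the first three covariant derivatives of a regularized function are bounded by $K$;
\item[(iii)] $\lVert\ddb u\rVert\leq K\lVert\Delta u\rVert$ for every regularized $u$.
\end{itemize}
\end{lem}

\begin{proof}
Item (i) holds on complete manifolds with a constant depending on the dimension and a lower Ricci bound; see \cite{Led}. For (ii), lift $e^{-t\Delta}v$ to a bounded solution of the heat equation on $\mathcal{X}$ and apply interior parabolic estimates, which are uniform by cocompactness.

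Item (iii) is trivial if $n=1$. If $n\geq 2$, $\omega$ is the K\"ahler form and $\alpha$ is a real $(1,1)$-form, then $\alpha\wedge\alpha\wedge\omega^{n-2}$ is a fixed positive multiple of $\big((\operatorname{tr}\alpha)^2-\lvert\alpha\rvert^2\big)\omega^n$. Take $\alpha=i\ddb u$ with $u$ smooth and compactly supported. The integral vanishes by Stokes' Theorem, and $\operatorname{tr}\alpha$ is a fixed multiple of $\Delta u$, so (iii) holds for such $u$. On a complete manifold these functions form a core for $\Delta$, so (iii) holds on the whole domain of $\Delta$.
\end{proof}

\section{Lattices in products} \label{ProdSect}

In this Section we prove the following, which gives Theorem \ref{IntroProdThm} when combined with Proposition \ref{BLProp}.

\begin{thm} \label{ProdThm}
Let $G=G_1\times G_2$, $\Lambda$ and $(\Lambda_k)$ be as in Theorem \ref{IntroProdThm}. Then $(\Lambda_k)$ is rigid.
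\end{thm}

The idea is that, after smoothing, the gradient of an almost invariant set in the direction of $G_1$ is almost invariant under $G_2$. By the spectral gap it must then be spread evenly over $\Lambda_k\backslash G$, whereas the boundary of the set lies above a small part of that space.

Since $G$ has a lattice, $G_1$ and $G_2$ are unimodular. Normalize Haar measure so that $\Lambda$ has covolume $1$. Choose an open, relatively compact, symmetric generating set $U_i\ni e$ for $G_i$, and let $\mu_i$ be the Haar measure on $U_i$, scaled to have mass $1$. For a square-integrable function $f$ on a measure-preserving right $G$-space, possibly with values in a Hilbert space, put:
\begin{equation*}
P_if(z)=\int f(zg)\,d\mu_i(g),\qquad D_i=1-P_i,\qquad D=D_1+D_2 .
\end{equation*}
The $P_i$ are commuting self-adjoint contractions, and:
\begin{equation} \label{DirichletEqn}
\langle D_if,f\rangle=\frac{1}{2}\int\lVert f(\,\cdot\,g)-f\rVert^2\,d\mu_i(g).
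\end{equation}
By our hypothesis and \cite[Section G.4]{BHV}, there is $\lambda>0$ such that $\langle D_if,f\rangle\geq\lambda\lVert f\rVert^2$ for both $i$, all $k$ and all $f\in L^2_0(\Lambda_k\backslash G)$.

Fix $k$ and a finite $\Lambda$-set $Z$ with an equivariant map to $\Lambda/\Lambda_k$. Put:
\begin{equation*}
\Omega=\Lambda\backslash(G\times\Lambda/\Lambda_k)\cong\Lambda_k\backslash G,\qquad\Omega'=\Lambda\backslash(G\times Z).
\end{equation*}
These are right $G$-spaces, and there is an equivariant map $p:\Omega'\to\Omega$ with finite fibres. Integration over $\Omega'$ amounts to summing over the fibres and then integrating over $\Omega$. We write $\lvert\cdot\rvert$ for measure, so that $\lvert\Omega\rvert=m_k$. The constants below are independent of $k$ and $Z$.

\begin{lem} \label{SpreadLem}
Let $f$ be a square-integrable function on $\Omega'$ with values in a Hilbert space $\mathcal{H}$, and let $W\subseteq\Omega'$ satisfy $\lvert W\rvert\leq\delta\lvert\Omega\rvert$. Then for $i=1,2$:
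\begin{equation*}
\int_W\lVert f(z)\rVert_{\mathcal{H}}^2\,dz\leq\frac{2}{\lambda}\langle D_if,f\rangle+2\delta\lVert f\rVert^2 .
\end{equation*}
\end{lem}

\begin{proof}
For $x\in\Omega$ let $\bar f(x)=\big(\sum_{p(z)=x}\lVert f(z)\rVert_{\mathcal{H}}^2\big)^{1/2}$. Then $\lVert\bar f\rVert=\lVert f\rVert$. Each $g\in G$ maps the fibre over $x$ bijectively to the fibre over $xg$, so (\ref{DirichletEqn}) and the triangle inequality give $\langle D_i\bar f,\bar f\rangle\leq\langle D_if,f\rangle$. If $a$ is the mean of $\bar f$, it follows that $\lVert\bar f-a\rVert^2\leq\langle D_if,f\rangle/\lambda$. Also $a^2\lvert\Omega\rvert\leq\lVert f\rVert^2$. The integral in the statement is at most:
\begin{equation*}
\int_{p(W)}\bar f^2\leq 2\lVert\bar f-a\rVert^2+2a^2\lvert p(W)\rvert ,
\end{equation*}
and $\lvert p(W)\rvert\leq\lvert W\rvert\leq\delta\lvert\Omega\rvert$.
\end{proof}

For a Borel set $E\subseteq\Omega'$, we measure the boundary of $E$ by:
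\begin{equation*}
b(E)=\langle D\one_E,\one_E\rangle=\frac{1}{2}\sum_{i=1}^2\int\lvert Eg\sd E\rvert\,d\mu_i(g).
\end{equation*}

\begin{lem} \label{ImproveLem}
There are $\epsilon,C>0$ such that, whenever $b(E)\leq\epsilon\lvert\Omega\rvert$, there exists $E_1\subseteq\Omega'$ with $b(E_1)\leq b(E)/2$ and $\lvert E\sd E_1\rvert\leq Cb(E)$.
\end{lem}

\begin{proof}
Write $b=b(E)$. We shall choose a large $T\geq 1$, and afterwards choose $\epsilon$ small in terms of $T$. The constants $C_1,C_2,\ldots$ do not depend on $T$. Let:
\begin{equation*}
u=P_1P_2e^{-TD}\one_E .
\end{equation*}
As $e^{-TD_i}$ is a convex combination of powers of $P_i$, we have $0\leq u\leq 1$. For $s\geq 0$ we have $(1-e^{-Ts})^2\leq Ts$ and $s^2e^{-2Ts}\leq s/T$, and moreover $0\leq D_i\leq 2$. The spectral theorem therefore gives:
\begin{gather}
\lVert u-\one_E\rVert\leq\lVert D_1\one_E\rVert+\lVert D_2\one_E\rVert+\lVert(1-e^{-TD})\one_E\rVert\leq 4\sqrt{Tb}, \label{ProdCloseEqn}\\
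\langle Du,u\rangle\leq b,\qquad\langle D_1D_2u,u\rangle\leq\lVert Du\rVert^2\leq b/T. \label{ProdEnergyEqn}
\end{gather}
By (\ref{ProdCloseEqn}), the set $V=\lbrace\lvert u-\one_E\rvert\geq 1/8\rbrace$ has measure at most $2^{10}Tb$.

We first bound the measure of $W=\lbrace 1/4\leq u\leq 3/4\rbrace$ independently of $T$. Let $\psi$ be an $8$-Lipschitz function equal to $1$ on $[1/4,3/4]$ and to $0$ outside $(1/8,7/8)$. Then $\psi(u)$ vanishes off $V$, and $\langle D_1\psi(u),\psi(u)\rangle\leq 64b$ by (\ref{DirichletEqn}). If $\epsilon$ is small then $\lvert V\rvert\leq\lvert\Omega\rvert/4$, and Lemma \ref{SpreadLem} gives:
\begin{equation*}
\lvert W\rvert\leq\lVert\psi(u)\rVert^2\leq 256b/\lambda .
\end{equation*}

Next let $J$ be the set of $z\in\Omega'$ such that $\lvert u(zg)-u(z)\rvert\geq 1/12$ for some $g\in\overline{U}_1\cup\overline{U}_2$. For each $i$, the function $u$ is the image under $P_i$ of a function with values in $[0,1]$. Hence for $g,g'\in G_i$ we have $\lvert u(zg)-u(zg')\rvert\leq\lVert g\mu_i-g'\mu_i\rVert_{L^1}$, and this is less than $1/24$ when $g'\in gO_i$, for a fixed relatively compact open neighbourhood $O_i$ of the identity. The continuous function $g\mapsto\mu_i(gO_i)$ is positive on the compact set $\overline{U}_i$. It follows that $\sum_i\int\lvert u(zg)-u(z)\rvert^2d\mu_i(g)$ is bounded below on $J$ by a positive constant independent of $T$. By (\ref{DirichletEqn}) and (\ref{ProdEnergyEqn}), the set $B=W\cup J$ therefore satisfies:
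\begin{equation*}
\lvert B\rvert\leq C_1b .
\end{equation*}

Now define $f_i:\Omega'\to L^2(\mu_i)$ by $f_i(z)(g)=u(zg)-u(z)$. Let $j\neq i$. Since $G_i$ and $G_j$ commute,
\begin{equation*}
\lVert f_i\rVert^2=2\langle D_iu,u\rangle\leq 2b,\qquad\langle D_jf_i,f_i\rangle=2\langle D_jD_iu,u\rangle\leq 2b/T .
\end{equation*}
If $\epsilon$ is small then $\lvert B\rvert\leq\lvert\Omega\rvert/T$. Applying Lemma \ref{SpreadLem} to $f_i$ and the operator $D_j$, we obtain:
\begin{equation*}
\int_B\int\lvert u(zg)-u(z)\rvert^2\,d\mu_i(g)\,dz\leq C_2b/T .
\end{equation*}

Finally, consider the level sets $\lbrace u>t\rbrace$ for $1/3<t<2/3$. If $z\notin B$ and $g\in U_i$, then $u(z)$ and $u(zg)$ are either both less than $1/3$ or both greater than $2/3$, so no such level set separates $z$ from $zg$. By the Cauchy-Schwarz inequality,
\begin{equation*}
\int_{1/3}^{2/3}b(\lbrace u>t\rbrace)\,dt\leq\frac{1}{2}\sum_{i=1}^2\int_B\int\lvert u(zg)-u(z)\rvert\,d\mu_i(g)\,dz\leq b\sqrt{C_1C_2/T}.
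\end{equation*}
Take $T\geq 36C_1C_2$. Then one of these level sets $E_1$ has $b(E_1)\leq b/2$. Since $E\sd E_1\subseteq V$, the Lemma holds with $C=2^{10}T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ProdThm}]
Suppose that $b(E)\leq\epsilon\lvert\Omega\rvert$. Iterating Lemma \ref{ImproveLem} gives a sequence of sets converging in measure to some $E'$, with $b(E')=0$ and $\lvert E\sd E'\rvert\leq 2Cb(E)$. The stabilizer of $\one_{E'}$ in $G$ is closed and contains almost every element of $U_1$ and of $U_2$, so it is all of $G$. The $G$-orbits in $\Omega'$ correspond to the $\Lambda$-orbits in $Z$. Hence, up to a null set, $E'$ is the image of $G\times A'$ for some $\Lambda$-invariant $A'\subseteq Z$.

Now let $Z_k$ and $A_k$ be as in Definition \ref{RigidDefn}. Let $\mathcal{F}\subseteq G$ be a Borel fundamental domain for $\Lambda$, identify $\Lambda\backslash(G\times Z_k)$ with $\mathcal{F}\times Z_k$, and put $E_k=\mathcal{F}\times A_k$. For $x\in\mathcal{F}$ and $g\in G$, define $\gamma(x,g)\in\Lambda$ by $\gamma(x,g)xg\in\mathcal{F}$. Then:
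\begin{equation*}
\frac{b(E_k)}{m_k}=\frac{1}{2}\sum_{i=1}^2\int\!\!\int_{\mathcal{F}}\frac{\lvert\gamma(x,g)A_k\sd A_k\rvert}{m_k}\,dx\,d\mu_i(g),
\end{equation*}
which tends to $0$ by (\ref{AlmostInvEqn}) and dominated convergence. For large $k$, the previous paragraph provides an invariant set $A_k'$ with $\lvert A_k\sd A_k'\rvert\leq 2Cb(E_k)=o(m_k)$.
\end{proof}

\section{Coverings of K\"ahler manifolds} \label{KahlerSect}

Throughout this Section $\mathcal{X}$ is as in Subsection \ref{HeatSubsect}, and we fix:
\begin{equation*}
\lambda>c(\mathcal{X})^2/4 .
\end{equation*}
We let $N$ be a connected $\mathcal{X}$-manifold with $\lambda_1(N)\geq\lambda$, and let $p:N'\to N$ be a finite covering, not necessarily connected. All constants depend only on $\mathcal{X}$ and $\lambda$.

\begin{ex} \label{HarnackEx}
\normalfont
We have $c(\mathbb{B}^n)=2$. By homogeneity it suffices to work at the origin of the unit ball, where our metric is the Euclidean one. A positive pluriharmonic function $w$ restricts to a positive harmonic function on the unit disc in a complex line containing $\nabla w(0)$. Harnack's inequality gives $\lvert\nabla w(0)\rvert\leq 2w(0)$, with equality for $w=\operatorname{Re}\frac{1+z_1}{1-z_1}$. What matters for us is that this constant does not grow with $n$.
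\end{ex}

\begin{thm} \label{IsopThm}
There are $\epsilon,C>0$ such that, for every $E\subseteq N'$ with $\Per(E)\leq\epsilon\vol(N)$, there is a union $E'$ of components of $N'$ with $\vol(E\sd E')\leq C\Per(E)$.
\end{thm}

In outline, we move $E$ until its boundary is almost minimal, and then run the heat flow for a long time. The resulting function is nearly pluriharmonic, so by Harnack's inequality it cannot decay quickly away from the boundary. The spectral gap of $N$, on the other hand, forces it to decay quickly. We start with the second of these points.

\begin{lem} \label{SmallSetLem}
Let $h$ be a bounded Lipschitz function on $N'$ which vanishes outside a set of volume at most $\delta\vol(N)$. Then $\lVert\nabla h\rVert^2\geq(1-\delta)\lambda\lVert h\rVert^2$.
\end{lem}

\begin{proof}
The function $\bar h(x)=\big(\sum_{p(z)=x}h(z)^2\big)^{1/2}$ on $N$ is bounded and Lipschitz, with $\lVert\bar h\rVert=\lVert h\rVert$ and $\lVert\nabla\bar h\rVert\leq\lVert\nabla h\rVert$. It vanishes outside a set of volume at most $\delta\vol(N)$, so $(\int\bar h)^2\leq\delta\vol(N)\lVert\bar h\rVert^2$. Thus the projection of $\bar h$ to $L^2_0(N)$ has squared norm at least $(1-\delta)\lVert h\rVert^2$, and we apply the bound $\lambda_1(N)\geq\lambda$.
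\end{proof}

\begin{lem} \label{HarnackLem}
Let $\tau>0$ and $c'>c(\mathcal{X})$. There is a constant $C_1$, depending only on $\mathcal{X}$, $\tau$ and $c'$, such that every regularized function $u$ on $N'$ satisfies:
\begin{equation*}
\vol\big(\lbrace u\geq\tau\text{ and }\lvert\nabla u\rvert>c'u\rbrace\big)\leq C_1\lVert\Delta u\rVert^2 .
\end{equation*}
\end{lem}

\begin{proof}
We may assume that $N'$ is connected. Use a tilde to denote lifts to $\mathcal{X}$. We claim that there are $R,\theta>0$, independent of $N'$ and $u$, such that at each point $x$ of the set in question:
\begin{equation} \label{LocalEqn}
\int_{B(\tilde x,R)}\lvert\ddb\tilde u\rvert^2\geq\theta .
\end{equation}
If not, take counterexamples $(\tilde u_j,\tilde x_j)$ with $R=j$ and $\theta=1/j$. After applying holomorphic isometries of $\mathcal{X}$ and passing to a subsequence, we may assume that $\tilde x_j\to y$. By Lemma \ref{HeatLem} (ii), we may also assume that $\tilde u_j$ converges in $C^2$ on compact sets to some $w:\mathcal{X}\to[0,1]$. Then $w$ is pluriharmonic, $w(y)\geq\tau$ and $\lvert\nabla w(y)\rvert\geq c'w(y)$. By the maximum principle $w$ is positive everywhere, and this contradicts $c'>c(\mathcal{X})$.

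For any measurable $f\geq 0$ on $N'$, unfolding gives:
\begin{equation*}
\int_{N'}\Big(\int_{B(\tilde x,R)}\tilde f\Big)dx=\int_{N'}f(x)\vol\big(B(\tilde x,R)\big)\,dx .
\end{equation*}
The balls of radius $R$ in $\mathcal{X}$ have uniformly bounded volume. Taking $f=\lvert\ddb u\rvert^2$, the result follows from (\ref{LocalEqn}) and Lemma \ref{HeatLem} (iii).
\end{proof}

We combine these two Lemmas using a near-extremal function for Hardy's inequality. This is the source of the constant $1/4$.

\begin{propn} \label{HardyProp}
There exist $\tau\in(0,1/2)$, constants $\delta,C_2>0$, and a nonzero Lipschitz function $\varphi:[0,1]\to[0,\infty)$ vanishing outside $[\tau,1/2]$, with the following property. If $u$ is a regularized function on $N'$ and $\vol(\lbrace\tau\leq u\leq 1/2\rbrace)\leq\delta\vol(N)$, then:
\begin{equation*}
\lVert\varphi(u)\rVert\leq C_2\lVert\Delta u\rVert .
\end{equation*}
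\end{propn}

\begin{proof}
Since $\lambda>c(\mathcal{X})^2/4$, we may choose $c'>c(\mathcal{X})$ and $\kappa,\delta>0$ such that, with $a=1/4+\kappa^2$:
\begin{equation*}
\sigma=(1-\delta)\lambda-a(c')^2>0 .
\end{equation*}
Let $\tau=e^{-\pi/\kappa}/2$. Define:
\begin{equation*}
\varphi(t)=\sqrt{t}\,\sin\big(\kappa\log(t/\tau)\big)\quad\text{for }\tau\leq t\leq 1/2,
\end{equation*}
and $\varphi=0$ elsewhere. Then $\varphi$ is nonnegative and Lipschitz, with constant $L$ say, and $\varphi''=-a\varphi/t^2$ on $(\tau,1/2)$. The function $H=\varphi\varphi'$ tends to $0$ at both ends of this interval, so it too is Lipschitz. It satisfies $\lvert H\rvert\leq L\varphi$, and $H'=(\varphi')^2-a\varphi^2/t^2$ away from the two endpoints.

Write $h=\varphi(u)$. The gradient of $u$ vanishes almost everywhere on $\lbrace u=\tau\rbrace$ and on $\lbrace u=1/2\rbrace$, so integration by parts gives:
\begin{equation*}
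\int H(u)\Delta u=\int H'(u)\lvert\nabla u\rvert^2=\lVert\nabla h\rVert^2-a\int_{\lbrace u\geq\tau\rbrace}h^2\frac{\lvert\nabla u\rvert^2}{u^2}.
\end{equation*}
The last integrand is at most $(c')^2h^2$ outside the exceptional set of Lemma \ref{HarnackLem}, and is at most $K^2/\tau^2$ everywhere. Using Lemma \ref{SmallSetLem}, we obtain:
\begin{equation*}
(1-\delta)\lambda\lVert h\rVert^2\leq\lVert\nabla h\rVert^2\leq a(c')^2\lVert h\rVert^2+\frac{aK^2C_1}{\tau^2}\lVert\Delta u\rVert^2+L\lVert h\rVert\lVert\Delta u\rVert .
\end{equation*}
Thus $\sigma\lVert h\rVert^2\leq aK^2C_1\tau^{-2}\lVert\Delta u\rVert^2+L\lVert h\rVert\lVert\Delta u\rVert$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{IsopThm}]
Let $\tau$, $\delta$, $C_2$ and $\varphi$ be as in Proposition \ref{HardyProp}. Choose $T\geq 1$ so that:
\begin{equation} \label{TChoiceEqn}
\frac{C_2K}{\sqrt{T}}<\frac{1}{2}\int_0^1\varphi(t)\,dt,
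\end{equation}
and set $\beta=\tau^2/(2KT)$ and $\epsilon=\delta\tau^2/(KT)$. Let $E\subseteq N'$ satisfy $\Per(E)\leq\epsilon\vol(N)$. By compactness and lower semicontinuity, some set $E'\subseteq N'$ minimizes:
\begin{equation*}
\Per(E')+\beta\vol(E\sd E').
\end{equation*}
Write $b=\Per(E')$. Comparison with $E$ shows that $b\leq\epsilon\vol(N)$ and that $\vol(E\sd E')\leq\Per(E)/\beta$. It therefore suffices to prove that $b=0$. By minimality and the triangle inequality, every measurable $Q\subseteq N'$ satisfies:
\begin{equation} \label{MinimalEqn}
\Per(Q)\geq b-\beta\vol(Q\sd E').
\end{equation}

Let $u=e^{-T\Delta}\one_{E'}$, a regularized function, and let $\nu$ be the spectral measure of $\one_{E'}$ with respect to $\Delta$. By Lemma \ref{HeatLem} (i),
\begin{equation*}
\int(1-e^{-s})\,d\nu(s)=\langle\one_{E'}-e^{-\Delta}\one_{E'},\one_{E'}\rangle\leq Kb .
\end{equation*}
For $s\geq 0$ we have the elementary inequalities:
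\begin{equation*}
(1-e^{-Ts})^2\leq T(1-e^{-s}),\quad se^{-2Ts}\leq 1-e^{-s},\quad s^2e^{-2Ts}\leq\frac{1-e^{-s}}{T}.
\end{equation*}
Integrating these against $\nu$ gives:
\begin{equation} \label{HeatEstEqn}
\lVert u-\one_{E'}\rVert^2\leq KTb,\qquad\lVert\nabla u\rVert^2\leq Kb,\qquad\lVert\Delta u\rVert^2\leq Kb/T .
\end{equation}

Let $V=\lbrace\lvert u-\one_{E'}\rvert\geq\tau\rbrace$, so that $\vol(V)\leq KTb/\tau^2$. We draw two conclusions. First, $V$ contains $\lbrace\tau\leq u\leq 1/2\rbrace$, and $\vol(V)\leq\delta\vol(N)$ by the choice of $\epsilon$, so Proposition \ref{HardyProp} applies to $u$. Second, for $\tau\leq t\leq 1/2$ we have $\lbrace u>t\rbrace\sd E'\subseteq V$, so $\Per(\lbrace u>t\rbrace)\geq b/2$ by (\ref{MinimalEqn}) and the choice of $\beta$. Now (\ref{CoareaEqn}), Proposition \ref{HardyProp} and (\ref{HeatEstEqn}) yield:
\begin{equation*}
\frac{b}{2}\int_0^1\varphi(t)\,dt\leq\int_{N'}\varphi(u)\lvert\nabla u\rvert\leq C_2\lVert\Delta u\rVert\lVert\nabla u\rVert\leq\frac{C_2Kb}{\sqrt{T}} .
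\end{equation*}
By (\ref{TChoiceEqn}), this forces $b=0$.
\end{proof}

We now pass from manifolds to finite actions. Together with Proposition \ref{BLProp}, the next result proves Theorem \ref{IntroKahlerThm}.

\begin{thm} \label{KahlerRigidThm}
Let $M=\Lambda\backslash\mathcal{X}$ be a connected $\mathcal{X}$-manifold. Let $\Lambda_k\leq\Lambda$ have finite indices $m_k\to\infty$, and suppose that $\lambda_1(\Lambda_k\backslash\mathcal{X})\geq\lambda>c(\mathcal{X})^2/4$ for all $k$. Then $(\Lambda_k)$ is rigid.
\end{thm}

\begin{proof}
Let $Z_k$ and $A_k$ be as in Definition \ref{RigidDefn}. Then $N_k'=\Lambda\backslash(\mathcal{X}\times Z_k)$ is a finite covering of $N_k=\Lambda_k\backslash\mathcal{X}$, and its components correspond to the $\Lambda$-orbits in $Z_k$. Choose a Borel fundamental domain $\mathcal{F}\subseteq\mathcal{X}$ for $\Lambda$ inside a closed Dirichlet domain, so that the part of $\mathcal{F}$ above any compact subset of $M$ is bounded. As a measure space, identify $N_k'$ with $\mathcal{F}\times Z_k$.

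Fix $\eta>0$. Since $M$ is complete and has finite volume, there is a compactly supported Lipschitz function $\chi:M\to[0,1]$ with $\int_M(1-\chi+\lvert\nabla\chi\rvert)\leq\eta$. We regard $\chi$ also as a function on $\mathcal{X}$. By a partition of unity, there is a compactly supported Lipschitz function $\theta\geq 0$ on $\mathcal{X}$ with $\sum_{g\in\Lambda}\theta(gx)=\chi(x)$ for all $x$. The formula:
\begin{equation*}
f_k(x,z)=\sum_{g\in\Lambda}\theta(gx)\one_{A_k}(gz)
\end{equation*}
defines a Lipschitz function $f_k:N_k'\to[0,1]$.

The set $\Sigma$ of those $g\in\Lambda$ for which $g\mathcal{F}$ meets the support of $\theta$ is finite. By (\ref{AlmostInvEqn}), all but $o(m_k)$ points $z\in Z_k$ satisfy $\one_{A_k}(gz)=\one_{A_k}(z)$ for every $g\in\Sigma$. For such $z$ we have $f_k=\chi\one_{A_k}(z)$ and $\lvert\nabla f_k\rvert=\lvert\nabla\chi\rvert\one_{A_k}(z)$ almost everywhere on $\mathcal{F}\times\lbrace z\rbrace$. For the remaining $z$, both $f_k$ and $\lvert\nabla f_k\rvert$ are bounded independently of $k$. Hence:
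\begin{equation*}
I_k=\int_{N_k'}\big(\lvert\nabla f_k\rvert+\lvert f_k-\one_{\mathcal{F}\times A_k}\rvert\big)\leq\eta\lvert A_k\rvert+o(m_k).
\end{equation*}
By (\ref{CoareaEqn}), there is $t\in(1/3,2/3)$ such that $E_k=\lbrace f_k>t\rbrace$ has $\Per(E_k)\leq 3I_k$. Moreover $\vol(E_k\sd(\mathcal{F}\times A_k))\leq 3I_k$.

We have $\lvert A_k\rvert=O(m_k)$ and $\vol(N_k)=m_k\vol(M)$. So if $\eta$ is small and $k$ is large, then Theorem \ref{IsopThm} applies to $E_k$, and gives an invariant set $A_k'\subseteq Z_k$ with:
\begin{equation*}
\vol(M)\lvert A_k\sd A_k'\rvert\leq 3(C+1)I_k .
\end{equation*}
As $\eta$ is arbitrary, the distance from $A_k$ to the nearest invariant set is $o(m_k)$.
\end{proof}

\begin{rmrk} \label{SharpRmrk}
\normalfont
The constant $1/4$ in Theorem \ref{IntroKahlerThm} is optimal. Let $M$ be the thrice-punctured sphere, so that $\mathcal{X}=\mathbb{B}^1$ and $c(\mathcal{X})^2/4=1$. Hide and Magee \cite{HidMag} show that for every $\eta>0$, $M$ has connected coverings of arbitrarily large degree with $\lambda_1\geq 1-\eta$ (in our normalization). Its fundamental group is free, and so is stable.
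\end{rmrk}

\begin{coroll} \label{LiouvilleCoroll}
Let $M$ be a connected compact K\"ahler manifold such that $\pi_1(M)$ is stable. Suppose that $\pi_1(M)$ has a linear representation over a number field whose image is not virtually soluble, or more generally that $M$ has connected finite coverings of unbounded degree with $\lambda_1$ bounded away from $0$. Then the universal cover $\mathcal{X}$ of $M$ carries a nonconstant bounded holomorphic function.
\end{coroll}

\begin{proof}
Given such a representation, restrict scalars, pass to a subgroup of finite index and divide by the radical of the Zariski closure. We obtain a subgroup of some $\GL_d(\mathbb{Q})$ whose Zariski closure is connected, semisimple and nontrivial. Its reductions modulo large primes form a family of expanders \cite{SalVar}, so the associated coverings of $M$ have $\lambda_1$ bounded away from $0$ \cite{Brooks}.

By Theorem \ref{IntroKahlerThm} we must now have $c(\mathcal{X})>0$, so $\mathcal{X}$ carries a nonconstant positive pluriharmonic function. As $\mathcal{X}$ is simply connected, this is the real part of a holomorphic function $f$, and $e^{-f}$ is bounded and nonconstant.
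\end{proof}

\section{Arithmetic groups} \label{ArithSect}

Let $F$, $\mathbf{G}$ and $S$ be as in the Introduction, and let $\mathbb{A}$ be the ring of ad\`eles of $F$. We need two results on the automorphic spectrum. The first is Clozel's solution of the $\tau$-conjecture, together with the fact that $\mathbf{G}(F_v)$-invariant functions are constant, which follows from strong approximation.

\begin{thm}[\cite{Cloz}] \label{ClozelThm}
If $v$ is a place of $F$ for which $\mathbf{G}(F_v)$ is noncompact, then $\mathbf{G}(F_v)$ has no almost invariant vectors in $L^2_0(\mathbf{G}(F)\backslash\mathbf{G}(\mathbb{A}))$.
\end{thm}

Suppose that $\mathbf{G}(F\otimes\mathbb{R})$ is the product of $\SU(n,1)$ and a compact group. A \emph{congruence complex hyperbolic manifold} is the quotient of $\mathbb{B}^n$ by a torsion-free congruence subgroup of such a group $\mathbf{G}(\mathcal{O}_F)$.

\begin{thm}[\cite{BerClo,BurSar}] \label{GapThm}
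Every congruence complex hyperbolic manifold $N$ of complex dimension $n\geq 2$ satisfies $\lambda_1(N)\geq n-1/4$.
\end{thm}

\begin{rmrk}
\normalfont
Let us indicate what this bound depends on. If $\mathbf{G}$ is the special unitary group of a Hermitian form over a field, then it contains an $F$-form $\mathbf{H}$ of $\SL_2$ preserving a complex geodesic. By the restriction theorem of Burger and Sarnak \cite{BurSar}, the spherical function attached to an eigenvalue $n^2-s^2$ of $N$, with $0<s<n$, restricts to an average of nonconstant spherical functions from the automorphic spectrum of $\mathbf{H}$. By the bound $3/16$ of Selberg and Gelbart-Jacquet, these are $O(e^{-r/2})$ at distance $r$. The original function is of order $e^{(s-n)r}$, so $s\leq n-1/2$, which is the stated bound. For the forms of $\SU(n,1)$ defined using division algebras we rely on the main theorem of Bergeron and Clozel \cite{BerClo}, which rests on work of Arthur and Mok, and gives a stronger bound. Any uniform lower bound greater than $1$ would do for our purposes.
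\end{rmrk}

\begin{thm} \label{MainThm}
Let $\Gamma$ be commensurable with an infinite group $\mathbf{G}(\mathcal{O}_S)$ which is not of real hyperbolic type. If $\Gamma$ is virtually free then it is stable. Otherwise it is not weakly locally stable.
\end{thm}

\begin{proof}
The first assertion is proved in \cite{LazLev}. Suppose that $\Gamma$ is not virtually free. It is finitely presented \cite{BorSer}, so it is enough to show that it is not weakly stable.

Let $S'$ be the set of $v\in S$ for which $\mathbf{G}(F_v)$ is noncompact; this is nonempty since $\Gamma$ is infinite. Without changing the commensurability class, we may assume that every finite place in $S$ lies in $S'$. Choose an odd rational prime $\ell$ lying below no place of $S$, let $\Lambda_k\leq\mathbf{G}(\mathcal{O}_S)$ be the principal congruence subgroup of level $\ell^k$, and put $\Lambda=\Lambda_1$. Then $\Lambda$ is a torsion-free lattice in $G=\prod_{v\in S'}\mathbf{G}(F_v)$, and the $\Lambda_k$ are normal subgroups of $\Lambda$ which decrease to $\lbrace e\rbrace$. By Proposition \ref{BLProp}, we need only show that $(\Lambda_k)$ is rigid.

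Suppose first that $\lvert S'\rvert\geq 2$. Partition $S'$ into two nonempty parts, and let $G=G_1\times G_2$ be the corresponding decomposition; both factors are compactly generated. By strong approximation, each $L^2_0(\Lambda_k\backslash G)$ is a $G$-subrepresentation of $L^2_0(\mathbf{G}(F)\backslash\mathbf{G}(\mathbb{A}))$. Theorem \ref{ClozelThm} shows that neither $G_1$ nor $G_2$ has almost invariant vectors in their direct sum, and Theorem \ref{ProdThm} applies.

Now suppose that $S'=\lbrace v\rbrace$. If $v$ is finite and $G$ has rank one, then $\Lambda$ acts properly and cocompactly on the Bruhat-Tits tree of $G$, so $\Gamma$ is virtually free, contrary to assumption. We have also excluded the case in which $G$ is locally isomorphic to some $\SO(n,1)$. Thus either $G$ has Property $(T)$, or $G\cong\SU(n,1)$ with $n\geq 2$; see \cite{BHV}. In the first case $\Lambda$ has Property $(T)$, and we use Example \ref{TEx}. In the second, Theorem \ref{GapThm} and Example \ref{HarnackEx} give:
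\begin{equation*}
\lambda_1(\Lambda_k\backslash\mathbb{B}^n)\geq 7/4>1=c(\mathbb{B}^n)^2/4
\end{equation*}
for all $k$, and we use Theorem \ref{KahlerRigidThm}.
\end{proof}

\begin{coroll}
Let $G$ be a connected semisimple Lie group of real rank at least two, with trivial centre and no compact factors. Then no irreducible lattice in $G$ is weakly locally stable.
\end{coroll}

\begin{proof}
By Margulis' arithmeticity theorem \cite{Marg}, such a lattice is commensurable with a group $\mathbf{G}(\mathcal{O}_F)$ for which $\mathbf{G}(F\otimes\mathbb{R})$ has real rank at least two. This group is neither virtually free nor of real hyperbolic type.
\end{proof}

\begin{coroll} \label{BallCoroll}
The conclusions of Theorem \ref{IntroIsopThm} hold.
\end{coroll}

\begin{proof}
The first conclusion is Theorem \ref{IsopThm} for $\mathcal{X}=\mathbb{B}^n$ and $\lambda=7/4$, which applies by Theorem \ref{GapThm}. For the second, let $\Sigma\subseteq N$ be a closed embedded hypersurface which is nonzero in homology modulo $2$. Cut two copies of $N$ along $\Sigma$ and glue them crosswise. This gives a connected double covering $N'$, in which either copy is a set of volume $\vol(N')/2=\vol(N)$ and perimeter $2\vol(\Sigma)$. By the first conclusion, either $2\vol(\Sigma)>\epsilon\vol(N)$ or $\vol(N)\leq 2C\vol(\Sigma)$. The result follows on enlarging $C$.
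\end{proof}

\section{Concluding remarks}

We have not dealt with the arithmetic groups of real hyperbolic type, and our method does not extend to them as it stands. If a closed arithmetic real hyperbolic manifold contains a totally geodesic hypersurface, then its congruence coverings contain such hypersurfaces of arbitrarily small relative volume, and the analogue of Theorem \ref{IntroIsopThm} is false. When there are no such hypersurfaces, the following question is natural. A positive answer would extend Theorem \ref{IntroMainThm} to these lattices, by Proposition \ref{BLProp}.

\begin{qu}
Let $\Lambda\backslash\mathbb{H}^n$ be a closed arithmetic real hyperbolic manifold with no closed immersed totally geodesic hypersurface. Do the principal congruence subgroups of $\Lambda$ form a rigid sequence?
\end{qu}

Nor have we settled the case of nonarithmetic lattices in $\SU(n,1)$. They have expanding families of coverings, but Theorem \ref{IntroKahlerThm} requires a gap of a definite size.

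\begin{qu}
Does every finite-volume quotient of $\mathbb{B}^n$, for $n\geq 2$, have connected finite coverings of unbounded degree whose first eigenvalues are bounded below by a constant greater than $1$?
\end{qu}

Finally, the almost-homomorphisms in Proposition \ref{BLProp} become genuine actions when a single point is restored. Our results therefore give no information on flexible stability, or on its local variant \cite{Brad,FGS}.

\begin{qu}
Is any lattice in $\SU(n,1)$, for $n\geq 2$, flexibly stable?
\end{qu}

\end{document}
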